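\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\alt}{\mathfrak{A}}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
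\newtheorem{prop}[thm]{Proposition}
\newtheorem{thml}{Theorem}
\newtheorem{corl}[thml]{Corollary}
\renewcommand{\thethml}{\Alph{thml}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Moret\'o's Conjecture on the Largest Height in a Block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $e$ be the largest height of an irreducible character in a $p$-block with defect group $D$. Brauer's height zero conjecture, now a theorem, says that $e=0$ exactly when $D$ is abelian. A quantitative version, proposed by Moret\'o in 2003, predicts that the character degrees of $D$ are at most $p^{f(e)}$ for some function $f$, and that the derived length of $D$ is at most logarithmic in $e$. We prove both statements for all blocks and all primes, with $f$ a polynomial.
\end{abstract}

\maketitle

\section{Introduction}

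In 1955, R. Brauer conjectured that the defect groups of a block are abelian if and only if all its irreducible characters have height zero. This is now a theorem, by work of R. Kessar and G. Malle \cite{KM}, L. Ruhstorfer \cite{Ruh}, and Malle, G. Navarro, A. A. Schaeffer Fry and P. H. Tiep \cite{MNST}. It says nothing about blocks whose heights are small but not all zero. Write $e(B)$ for the largest height in a $p$-block $B$ and, for a $p$-group $P$, write $p^{e(P)}$ for its largest irreducible character degree. A. Moret\'o conjectured in \cite{Mor04} that if $D$ is a defect group of $B$, then $e(D)$ is bounded in terms of $e(B)$, and the derived length $\dl(D)$ is bounded logarithmically in $e(B)$. Both problems are listed as open in \cite[Section 4.2]{Mor26}. Our main result solves the first.

\begin{thml}\label{A}
There is an absolute constant $C$ such that $e(D)\leq C\,e(B)^5$ for every prime $p$ and every $p$-block $B$ of a finite group with defect group $D$.
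\end{thml}

Since the bound is polynomial, it also solves the second.

\begin{corl}\label{B}
There is an absolute constant $C$ such that every defect group $D$ of a $p$-block $B$ has an abelian normal subgroup of index at most $p^{C e(B)^5}$ and satisfies
\[\dl(D)\leq 5\log_2(e(B)+1)+C.\]
\end{corl}

For $p$-solvable groups, D. Gluck and T. R. Wolf \cite{GW} proved the linear bound $\dl(D)\leq 2e(B)+1$. Moret\'o verified his conjectures for general linear and symmetric groups (see \cite{Mor04, GMS}). The analogue of Theorem \ref{A} for the set of all irreducible characters of a group follows from work of Moret\'o and Wolf \cite{MW} for solvable groups, and of Y. Yang and G. Qian \cite{YQ} in general. A further conjecture in \cite{Mor04}, on the number of distinct heights, is not considered here.

\medskip

Our strategy comes from the solution of Brauer's Problem 21 for principal blocks by Moret\'o, N. Rizo and Schaeffer Fry \cite{MRS}, since extended to all blocks by X. Fan \cite{Fan}. In \cite{MRS}, one invariant of the block bounds the number of relevant factors in a normal series, and each factor is then bounded separately. Simple factors are told apart by supports, automorphisms are controlled by semisimple characters attached to $p$-elements, and the proof ends in a group where all characters lie in one block. We follow this plan with $e(B)$ in place of the number of characters. The height zero theorem shows that at most $e(B)$ factors of a subnormal series meet the defect group in a nonabelian section (Corollary \ref{count}).

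The new difficulty is that a nonprincipal block has no trivial character. On passing to a quotient one must also pass to an inertia group, which may destroy a large alternating composition factor. Proposition \ref{alt} overcomes this. Our regular orbit counts and colourings of permutation domains are standard techniques (compare \cite{MW, Ser}), and the classification of finite simple groups is used throughout.

\medskip

Section \ref{sec:simple} treats almost simple groups. Alternating composition factors are bounded in Section \ref{sec:alt}, and groups without components are studied in Section \ref{sec:nocomp}. We prove Theorem \ref{A} and Corollary \ref{B} in Section \ref{sec:proof}.

\section{Heights in almost simple groups}\label{sec:simple}

From now on $e$ is a positive integer, and the constants implied by $O(\cdot)$ are absolute. Unless we say otherwise, $B$ is a $p$-block of a finite group $G$ with defect group $D$ and $e(B)\leq e$. The goal of this section is the following.

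\begin{thm}\label{semisimple}
Let $E$ be a product of components of $G$, each of which is normal in $G$. Then $e(D/\bC_D(E))=O(e^3)$.
\end{thm}

\subsection{Notation and General Lemmas}

Let $\nu$ be the $p$-adic valuation. We write $\nu(G)$, $\nu(G:H)$ and $\nu(\chi)$ for the valuations of $|G|$, $|G:H|$ and $\chi(1)$. We use the results on covering blocks in \cite[Chapter 9]{Nav} freely. For $p$-groups $R\leq P$ and $N_1,N_2\lhd P$ we have
\begin{equation}\label{pgroups}
\begin{gathered}
e(R)\leq e(P)\leq e(R)+\nu(P:R),\\
e(P/(N_1\cap N_2))\leq e(P/N_1)+e(P/N_2).
\end{gathered}
\end{equation}
Say that $P$ has \emph{width} at most $s$ if it has a subnormal series with $s$ cyclic factors. Sections inherit this property, and if $P$ also has exponent at most $p^k$, then $\nu(P)\leq sk$.

\begin{lem}\label{normalp}
Let $Q$ be a normal $p$-subgroup of $G$.
\begin{enumerate}
\item[(a)] If $\chi\in\Irr(B)$, then some $\psi\in\Irr(D)$ with $\nu(\psi)\leq\hgt(\chi)$ lies over a constituent of $\chi_Q$.
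\item[(b)] If $G=D\bC_G(Q)$, then $e(D)\leq e+e(D/Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $G$. A lattice affording $\chi$ is relatively $D$-projective. By Mackey's formula and Green's indecomposability theorem, $\chi_P$ is a sum of characters $\zeta^P$ with $\zeta\in\Irr(P\cap D^g)$ and $g\in G$. One of them has $\nu(\zeta^P)\leq\nu(\chi)$, so that $\nu(\zeta^{D^g})\leq\hgt(\chi)$. A conjugate of a constituent of $\zeta^{D^g}$ proves (a).

For (b), let $\psi\in\Irr(D)$ lie over $\mu\in\Irr(Q)$. Some character of $B$ lies over $\mu$, and all $G$-conjugates of $\mu$ are $D$-conjugates. By (a), there is $\psi_0\in\Irr(D|\mu)$ with $\nu(\psi_0)\leq e$. Then $\psi$ is a constituent of $\psi_0(1_Q)^D$, hence of $\psi_0\beta$ for some $\beta\in\Irr(D/Q)$.
\end{proof}

The next lemma combines results of M. Murai \cite{Mur}, Rizo \cite{Riz} and B. Sambale \cite{Sam}.

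\begin{lem}\label{quotient}
Let $N\lhd G$, and let $\chi\in\Irr(B)$ lie over $\theta\in\Irr(N)$. Then $\hgt(\chi)\geq\hgt(\theta)$. Suppose that equality holds, as it does when $\hgt(\chi)=0$. Then, after replacing $\theta$ by a conjugate, $D\leq G_\theta$, and there are a group $G^*$, a central $p'$-subgroup $Z^*$ with $G^*/Z^*\cong G_\theta/N$, and a block $B^*$ of $G^*$ whose defect group maps onto $DN/N$, such that $\hgt(\theta)+e(B^*)\leq e(B)$.
\end{lem}

\begin{proof}
Let $(\hat G,\hat Z,\lambda)$ be the standard character triple isomorphic to $(G_\theta,N,\theta)$, with $\hat Z$ central. Let $\hat B$ be the block, with defect group $\hat D$, containing the image of the Clifford correspondent of $\chi$. By \cite{Riz}, the characters $\hat\xi\in\Irr(\hat B|\lambda)$ correspond to characters in a single block of $G_\theta$, and the image $R/N$ of $\hat D$ lies in the image of a defect group of that block. So the $\hat\xi$ give characters $\xi\in\Irr(B|\theta)$, and we may assume that $R\leq DN$. Comparing degrees,
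\[\hgt(\xi)=\hgt(\theta)+\nu(DN:R)+\hgt(\hat\xi).\]
This proves the inequality. In the case of equality, $R=DN$ and $\Irr(\hat B|\lambda)$ contains a character of height zero. By Lemma \ref{normalp}(a), $\lambda_p$ extends to $\hat D$.

We now argue as in \cite{Sam}. The central subgroup $\hat Z_p$ meets the focal subgroup of $\hat B$ inside $\hat D'$. Hence $\lambda_p$ has an extension to $\hat D$ that is trivial on the focal subgroup. The Brou\'e--Puig $*$-construction with this extension is a height preserving bijection from $\Irr(\hat B|1_{\hat Z_p})$ to $\Irr(\hat B|\lambda_p)$. Take for $B^*$ the block of $G^*=\hat G/\hat Z_p$ dominated by $\hat B$.
\end{proof}

\begin{cor}\label{count}
Let $G=G_0\rhd G_1\rhd\cdots\rhd G_s$ be a subnormal series. Each $G_i$ has a block $B_i$ with defect group $D\cap G_i$ and $e(B_i)\leq e$. At most $e$ of the groups $(D\cap G_{i-1})/(D\cap G_i)$ are nonabelian.
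\end{cor}

\begin{proof}
Let $B_0=B$, and let $B_i$ be a block with defect group $D\cap G_i$ covered by $B_{i-1}$. Lemma \ref{quotient} gives $e(B_i)\leq e(B_{i-1})$. If equality holds, apply that lemma to a character $\theta$ of largest height in $B_i$. Then $e(B^*)=0$, so $(D\cap G_{i-1})/(D\cap G_i)$ is abelian by the height zero theorem.
\end{proof}

\begin{lem}\label{exp}
Suppose that $G=MD$ with $M\lhd G$, and let $b$ be the block of $M$ covered by $B$. Let $x\in D$ and $y=x^{p^e}$.
\begin{enumerate}
\item[(a)] The element $y$ fixes every character of $b$, and maps every element of $D\cap M$ to an $M$-conjugate.
\item[(b)] If $D\cap M\leq A\lhd D$ with $A$ abelian, then $y$ centralizes $A$.
\end{enumerate}
\end{lem}

\begin{proof}
A character of $B$ over $\theta\in\Irr(b)$ has height at least $\nu(G:G_\theta)$. As $G/M$ is a $p$-group, $y$ fixes $\theta$. No element of $D\cap M$ is a common zero of $\Irr(b)$, so block orthogonality gives the rest of (a). For (b), replace $M$ by $MA$, so that $A=D\cap M$. All characters of $b$ have height zero and, by (a), extend to $M\langle y\rangle$. So the block of $M\langle y\rangle$ covering $b$ has only characters of height zero, and its defect group $A\langle y\rangle$ is abelian.
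\end{proof}

Let $S$ be a nonabelian simple group. If $S$ is of Lie type in characteristic $r$, let $F_r$ be the standard field automorphism. Let $\Out_0(S)$ be the $p'$-part of the group of outer diagonal automorphisms, and let $\Out_1(S)$ be generated by the outer diagonal automorphisms and the $p$-part of $F_r$. For other $S$, let both groups be trivial. By \cite[Theorem 2.5.12]{GLS}, they are normal in $\Out(S)$, and $\Out_1(S)/\Out_0(S)$ is a $p$-group. The Sylow $p$-subgroups of $\Out(S)/\Out_1(S)$ have exponent at most $p$ and order at most $p^2$. The $p$-subgroups of $\Out(S)$ have width $O(1)$, and the order formulas give $\nu(\Out(S))=O(\nu(S))$ if $p$ divides $|S|$.

\begin{lem}\label{outer}
Suppose that $\bZ(G)$ is a $p'$-group and $\prod S_i\leq G/\bZ(G)\leq\prod\Aut(S_i)$, with $S_i$ nonabelian simple. Let $E$ be the product of the components, and let $M\leq G_1$ be the preimages in $G$ of $\prod\Out_0(S_i)$ and $\prod\Out_1(S_i)$.
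\begin{enumerate}
\item[(a)] There is a block $b_M$ of $M$, with defect group $D\cap E$ and $e(b_M)\leq e$, such that $x^{p^{e+1}}$ satisfies the conclusions of Lemma \ref{exp}(a) for every $x\in D$.
\item[(b)] If $D\cap E\leq R\lhd D$ with $R$ abelian, then $R$ lies in an abelian normal subgroup $A$ of $D$ such that $D/A$ has exponent at most $p^{e+2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D_1=D\cap G_1$. The subgroup $MD_1$ is subnormal in $G$, we have $D\cap M=D\cap E$, and $x^p\in D_1$ for all $x\in D$. So Corollary \ref{count} and Lemma \ref{exp} give (a). For (b), let $A\geq R$ be a maximal abelian normal subgroup of $D$. By Lemma \ref{exp}(b), $y=x^{p^{e+1}}$ centralizes $A\cap D_1$, which contains $[A,y]$ and $A^p$. Thus $[a,y^p]=[a,y]^p=[a^p,y]=1$ for $a\in A$, and $y^p\in\bC_D(A)=A$.
\end{proof}

\subsection{Symmetric Groups and Defining Characteristic}

\begin{lem}\label{sym}
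If $m$ is large enough, independently of $p$, then $\alt_m$ has an irreducible character $\chi$, and $2.\alt_m$ a faithful one, with $\nu(\chi)\geq\nu(m!)/2$. Also, for every $w$, some $\phi\in\Irr(\sym_w)$ has $\nu(\phi)\geq\nu(w!)/2-O(1)$.
\end{lem}

\begin{proof}
For $p\geq 11$, every $m$ is the size of a $p$-core \cite{GO} and of a $\bar p$-core \cite{Kim}, so there are characters of defect zero. For $p\leq7$, the sizes of the $p$-cores, and of the $\bar p$-cores if $p$ is odd, include all values of a quadratic polynomial in each residue class modulo $p$. Hence $\sym_m$ and its double cover have blocks of weight $O(\sqrt m)$, faithful if desired for odd $p$ (see \cite{Ols}). Every character in such a block has $\nu(\chi)\geq\nu(m!)-O(\sqrt m)$. For $p=2$, each block of the double cover contains faithful characters.
\end{proof}

\begin{lem}\label{defchar}
Let $L$ be quasisimple of Lie type in characteristic $p$, with $p'$-center and nonabelian Sylow $p$-subgroups. If $L$ has a block $b$ of positive defect with $e(b)\leq e$, then $\nu(L)=O(e^2)$.
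\end{lem}

\begin{proof}
Ignoring finitely many groups, $L$ is a central quotient of $\bG^F$, with $\bG$ simply connected of rank $l$ over a field of order $q=p^f$. The block $b$ has full defect and consists of all characters over some central character $\zeta$, apart from the Steinberg character \cite[Theorem 6.18]{CE04}. By Jordan decomposition, the $p$-parts of the degrees in a series $\cE(\bG^F,s)$ are those of the unipotent characters of $\bC^\circ_{\bG^*}(s)^F$. These are given in \cite[Sections 13.8, 13.9]{Car}.

If $l$ is bounded, every nontrivial $p$-part has valuation at least $f/2-O(1)$. One occurs in $b$ by the height zero theorem, so $f=O(e)$.

Now let $l$ be large. Choose an $F$-stable Levi subgroup $\bM$ of type $A_{l-2}$ whose derived subgroup acts faithfully on the natural module and fixes a nonzero vector. Then $[\bM,\bM]\cap\bZ(\bG)=1$. So $\zeta$ extends to a linear character of $\bM^F/[\bM,\bM]^F$, which corresponds to some $s\in\bZ(\bM^*)^F$. All of $\cE(\bG^F,s)$ lies over $\zeta$. The group $\bC^\circ_{\bG^*}(s)$ has a classical factor of rank at least $l-2$, and this has a unipotent character, other than its Steinberg character, of degree divisible by $q^l$. Thus $fl\leq e$ and $\nu(L)\leq fl^2\leq e^2$.
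\end{proof}

\subsection{Groups of Lie Type of Bounded Rank}

In this subsection and the next, $G$ has a quasisimple normal subgroup $L$ such that $\bC_G(L)=\bZ(G)$ is a $p'$-group. The group $S=L/\bZ(L)$ is of Lie type over $\FF_q$, where $q=r^f$ and $r\neq p$. We view $D$ inside $\Aut(S)$ and let $D^\circ$ be its subgroup of inner-diagonal automorphisms. With $G_1$, $M$ and $b_M$ as in Lemma \ref{outer}, fix $x\in D$ generating the cyclic group $(D\cap G_1)/D^\circ$. Note that $\nu(D:D\cap G_1)\leq2$.

\begin{prop}\label{bounded}
If $S$ has bounded rank, then $e(D)=O(e)$.
\end{prop}

\begin{proof}
Embed the inner-diagonal automorphisms in $\GL_m(\bar\FF_r)$, with $m=O(1)$, so that $F_r$ raises matrix entries to the $r$th power. The $p$-group $D^\circ$ is monomial. By the Chermak--Delgado theorem, it has a characteristic abelian subgroup $A$ with $\nu(D^\circ:A)=O(1)$.

Write $x=gF_r^k$ with $g$ inner-diagonal. Then $x$ permutes the $m$ weights of $A$ up to raising them to the power $r^k$. Hence $x^{m!}$, and so also $y=x^{m!p^{e+1}}$, acts on $A$ as a power map. By Lemma \ref{outer}(a), $u$ and $u^y$ have the same eigenvalues for all $u\in A\cap L$. It follows that $y^{m!}$ centralizes $A\cap L$. Since $\nu(A:A\cap L)=O(1)$, some $z=x^{p^{e+O(1)}}$ centralizes $A$. The abelian subgroup $A\langle z\rangle$ has index $p^{O(e)}$ in $D$.
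\end{proof}

\subsection{Classical Groups}

\begin{prop}\label{classical}
If $S$ is classical of large rank and $D\cap L$ is nonabelian, then $e(D)=O(e)$.
\end{prop}

\begin{proof}
Write $L$ as a quotient of $\bG^F$ with $\bG$ simply connected, and take a regular embedding $\bG\leq\wt\bG$, with $\wt\bG$ a general linear group in type $A$. Let $b$ be a block of $L$ covered by $b_M$. Let $\wt b\subseteq\cE_p(\wt\bG^F,s)$ cover the block of $\bG^F$ dominating $b$, and let $\wt D$ be a defect group of $\wt b$. Then $D^\circ$ is isomorphic to a section of $\wt D$.

Let $\bH$ be dual to the connected group $\bH^*=\bC_{\wt\bG^*}(s)$. There are a unipotent block $c$ of $\bH^F$, with defect group isomorphic to $\wt D$, and a height preserving bijection $\Irr(c)\to\Irr(\wt b)$. We distinguish two cases.
\begin{enumerate}
\item[(i)] If $\bG$ has type $A$ or $p=2$, then $\bH$ is a Levi subgroup and the assertion is \cite[Theorem 1.1]{BDR}. The bijection sends $\cE(\bH^F,t)$ into $\cE(\wt\bG^F,st)$. For $t\in[\bH^*,\bH^*]^F$, the characters obtained are trivial on $\bZ(\bG^F)_p$, and so have constituents in $b$.
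\item[(ii)] Otherwise it is \cite[Theorem 1.4]{Eng}. Here $p$ is odd, while $\bZ(\bG^F)$ and the group of outer diagonal automorphisms are $2$-groups. So $e(c)=e(b)\leq e$.
\end{enumerate}

(I) We first show that $e(\wt D)=O(e)$. To the $i$th $F$-orbit of simple factors of $\bH$ we attach a reflection group $W_i$. For odd $p$, it is the corresponding factor of the relative Weyl group of the cuspidal pair defining $c$ \cite{CE94}. It has the form $G(d,1,w_i)$ or $G(2d,2,w_i)$ with $p\nmid d$, where $w_i$ is the weight. For $p=2$, the block $c$ is principal and equals $\cE_2(\bH^F,1)$ \cite[Theorem 21.14]{CE04}. We then let $W_i$ be the Weyl group of the factor, taken to be of type $B_{n-1}$ for a factor ${}^2D_n$. In either case, $W_i$ has a quotient $\sym_{w_i}$ with $\nu(W_i)=O(\nu(w_i!))$, and the following hold.
\begin{itemize}
\item The group $\wt D$ has an abelian normal subgroup of index $p^{O(\sum\nu(W_i))}$, by \cite{CE94} and \cite[Theorem 4.10.2]{GLS}.
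\item For any $\phi_i\in\Irr(W_i)$, the block $c$ has a unipotent character of height at least $\sum\nu(\phi_i)$, and of height zero if all $\phi_i$ are trivial.
\end{itemize}
For odd $p$, the second statement is the hook formula for unipotent degrees, which gives equality (see also \cite[Section 6]{Mal}). For $p=2$, the generic degree labelled by $\phi_i$ is a rational multiple of a product of cyclotomic polynomials $\Phi_n$ with $n>1$. It takes the value $\phi_i(1)$ at $1$, after a change of sign of the variable in the unitary case. Now use that $\nu(\Phi_n(z))\geq\nu(\Phi_n(1))$ for odd $z$.

By Lemma \ref{sym} and the It\^o--Michler theorem, we can choose $\phi_i$ with $\nu(W_i)=O(\nu(\phi_i))$, unless $p\leq3$ and $W_i\cong\sym_p$. In that case the factor has type $A_{p-1}$ and $c$ is principal on it. We then use instead the semisimple character of a $p$-element $t_i$ of the dual factor with $p$ distinct eigenvalues and determinant one. Its degree is divisible by $p$, and it lies in the principal block \cite[Theorem 21.13]{CE04}. Altogether, with $t=\prod t_i$, we find a character in $\cE(\bH^F,t)\cap\Irr(c)$ whose height $h$ satisfies $\sum\nu(W_i)=O(h)$.

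In case (ii) we have $h\leq e$. In case (i), the number of constituents of the corresponding character on $\bG^F$ has $p$-part at most $4$. This is clear outside type $A$. In type $A$ the number counts the scalars stabilizing the character; a $p$-element among them permutes the eigenvalues of each $t_i$, and is trivial if $t=1$. Comparing with a character of height zero in $\cE(\wt\bG^F,s)$ gives $h\leq e+2$. Hence $e(D^\circ)\leq e(\wt D)=O(e)$.

(II) It remains to show that $\nu(D:D^\circ)=O(e)$. Put $a=\nu(q^{2(p-1)}-1)$, so that $\nu(f)<a$. As $\wt D$ is nonabelian, $p$ divides some $|W_i|$.

In case (ii), this factor has weight $w\geq p$ and contributes $a'w+\nu(w!)$ to the defect of $c$, for some $a'\geq a$. Take a $p$-element $t$ of the dual factor whose centralizer is the product of a cyclic torus with $p$-part $p^{a'+1}$ and a classical group in which the same core has weight $w-p$. By \cite[Main Theorem]{CE94}, $c$ meets $\cE(\bH^F,t)$. The characters so obtained have height at least $a'(p-1)$. Thus $\nu(f)<e$, as required.

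In case (i), let $\zeta\in\bar\FF_r$ have order $p^{a-1}$. The dual factor contains an element $t$ of determinant one built from two blocks, with eigenvalues the conjugates of $\zeta$ and of $\zeta^{-1}$, and the identity elsewhere. For $p=2$, take $t$ in a subgroup $\SL_2$ generated by root subgroups. For odd $p$ the weight is at least $2$, so in both cases $c$ meets $\cE(\bH^F,t)$. Hence $b$ has a character in the series of the image of $st$.

By Lemma \ref{outer}(a), $y=x^{p^{e+1}}$ maps this character to a diagonal conjugate. If $y=gF_r^k$ with $g$ inner-diagonal, it follows that the images of $t$ and $t^{r^k}$ in $\bG^*$ are conjugate. The values of the roots at $t$ form a set of size $O(p^2)$ containing $\zeta^2$, and this set is stable under $r^k$th powers. So the order of $r^k$ modulo $p^{a-2}$ is $O(p^2)$. On the other hand, if $F_r^k$ has order $p^j$ on $S$, then $\nu(r^{2(p-1)k}-1)\leq a-j+1$. Therefore $j=O(1)$ and $\nu(D:D^\circ)\leq e+O(1)$.
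\end{proof}

\subsection{The Proof of Theorem \ref{semisimple}}

\begin{proof}[Proof of Theorem \ref{semisimple}]
(I) Suppose that $E=L$ is quasisimple. We claim that $e(D/\bC_D(L))=O(e^2)$. Apply Lemma \ref{quotient} to $N=\bC_G(L)$ and a character of height zero. The inertia group contains $L$, so we may assume that $\bC_G(L)=\bZ(G)$ is a $p'$-group. If $D\cap L$ is abelian, then Lemma \ref{outer}(b) applies, because $D/(D\cap L)$ has width $O(1)$. So let $D\cap L$ be nonabelian. Groups of Lie type are covered by Lemma \ref{defchar} and Propositions \ref{bounded} and \ref{classical}, and finitely many groups may be ignored.

This leaves $L=\alt_m$ or $2.\alt_m$. The block of $L$ is covered by a block of $\sym_m$ or its double cover, of weight $w$ say. Its defect group is a Sylow $p$-subgroup of $\sym_{pw}$, which has an abelian subgroup of index $p^{\nu(w!)}$. By the hook and bar formulas \cite{Ols}, its heights include $\nu(\phi)$ for all $\phi\in\Irr(\sym_w)$. Lemma \ref{sym} gives $\nu(w!)=O(e)$, and the claim follows.

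(II) Now let $E=L_1\cdots L_t$. Put $G_0=G$ and, as long as $D\cap G_j$ induces a nonabelian group on some $L_i$, put $G_{j+1}=\bC_{G_j}(L_i)$. By Corollary \ref{count}, this stops at some $G_s$ with $s\leq e$. Let $E_1$ be the product of the $s$ components used, and $E_2$ the product of the others. By (I) and \eqref{pgroups}, $e(D/\bC_D(E_1))=O(e^3)$.

Let $R$ be the image of $D\cap G_s$ in $\bar D=D/\bC_D(E_2)$. It is abelian and normal. An element of $D$ inducing an inner automorphism on $E_j$ lies in $(D\cap E_j)\bC_D(E_j)$, by the form of defect groups in central products. So $R$ contains all inner automorphisms in $\bar D$, and $\bar D/R$ is a section of the outer automorphism groups of the components of $E_1$. Thus $\bar D/R$ has width $O(e)$. Apply Lemma \ref{quotient} to $N=\bC_G(E_2)$, and then Lemma \ref{outer}(b). This gives $e(\bar D)=O(e^2)$, and \eqref{pgroups} finishes the proof.
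\end{proof}

\section{Alternating composition factors}\label{sec:alt}

Call $B$ \emph{reduced} if every block of a normal subgroup covered by $B$ is $G$-invariant, $\bO_{p'}(G)$ is central, and the block below $B$ of each component is not nilpotent. In this section $B$ is reduced. Let $Q=\bO_p(G)$, let $E$ be the product of all components, and let $K$ consist of the elements that normalize every component and centralize every chief factor of $G$ below $Q$. Let $b_K$ be the block of $K$ covered by $B$.

\begin{lem}\label{K}
We have $\bC_K(E)=\bF(G)$, and $K/E$ is solvable. The block $B$ is the only one covering $b_K$, and $DK/K$ is a Sylow $p$-subgroup of $G/K$. If $K\leq X$ with $X$ subnormal in $G$, and $\theta\in\Irr(b_K)$, then
\begin{equation}\label{rel}
\nu(\chi)-\nu(\theta)\leq e\qquad\text{for all }\chi\in\Irr(X|\theta).
\end{equation}
\end{lem}

\begin{proof}
The group $\bC_K(E)$ induces a $p$-group on $Q$, and $\bC_G(QE)\leq\bF(G)=\bZ(G)Q$. This gives the first assertion, and the second follows from Schreier's conjecture. The group $D\cap K$ contains $Q$ and a noncentral element of each component, so $\bC_G(D\cap K)\leq K$. The statements on $B$ and $D$ now follow from \cite[9.17, 9.19, 9.20]{Nav}, and they hold equally in $X$. Therefore $\nu(\chi)-\nu(\theta)=\hgt(\chi)-\hgt(\theta)$, which is at most $e$ by Corollary \ref{count}.
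\end{proof}

The main result of this section is the following, where $m_0$ is a large absolute constant.

\begin{prop}\label{alt}
Let $K\leq M\lhd X$ with $X$ subnormal in $G$. Suppose that $X/M=\alt_{m_1}\times\cdots\times\alt_{m_s}$, where $m_i\geq\max(m_0,p)$ for all $i$. Then $\sum\nu(m_i!)\leq4e$.
\end{prop}

An \emph{affine space} for a group $T$ is a $T$-set on which a finite $T$-module, its \emph{linear part}, acts regularly and compatibly with $T$. We will use the following consequence of the theorem of M. W. Liebeck and A. Shalev \cite[Theorem 1.1]{LS} and the $2$-generation of simple groups: if $S$ is nonabelian simple and $1\neq x\in S$, then
\begin{equation}\label{LS}
S\text{ is generated by }O(\log|S|/\log|x^S|)\text{ conjugates of }x.
\end{equation}
We also note that
\begin{equation}\label{eighth}
p\leq m\ \text{ and }\ \nu(m'!)>\nu(m!)/2\qquad\text{imply}\qquad m'>m/8,
\end{equation}
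since $\nu(m!)\geq m/(2p)$ and $\nu(m'!)\leq 2m'/p$.

\begin{lem}\label{affine}
Let $m\geq p$ be large, and let $\cA$ be an affine space for $\alt_m$ with irreducible linear part $W$. Then some point stabilizer $U$ is $\alt_m$ or $\alt_{m-1}$, or satisfies $\nu(U)\leq\nu(m!)/2$.
\end{lem}

\begin{proof}
Let $r$ be the characteristic of $W$. If $W$ is trivial, then $\alt_m$ acts trivially. Suppose that $W$ is the fully deleted permutation module. It is a summand of the natural permutation module of $\alt_m$ if $r\nmid m$, and of $\alt_{m-1}$ if $r\mid m$. By Shapiro's lemma, the first cohomology of that group in $W$ vanishes, so it has a fixed point.

In all other cases $\dim W\geq m(m-5)/4$, by a theorem of G. D. James \cite{Jam}. By \eqref{eighth}, a $p$-subgroup $P$ with $\nu(P)>\nu(m!)/2$ moves more than $m/8$ points. So it contains an element $x$ moving at least $m/16$ points. Such an $x$ has at least $\lfloor m/32\rfloor!$ conjugates, so $O(1)$ of them generate $\alt_m$ by \eqref{LS}. Hence $x$ fixes a proportion at most $2^{-\epsilon m^2}$ of $\cA$, for an absolute constant $\epsilon>0$. There are fewer than $m!$ such elements, so some point is fixed by none of them.
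\end{proof}

In the situation of Proposition \ref{alt}, call $T\leq X$ \emph{admissible}, with index set $I\subseteq\{1,\ldots,s\}$, if the following hold.
\begin{itemize}
\item The image of $T$ in $\prod_{i\in I}\alt_{m_i}$ is a natural subgroup $\prod_{i\in I}\alt_{m_i'}$, where $\nu(m_i'!)>\nu(m_i!)/2$.
\item For $i\notin I$, the image $U_i$ of $T$ in $\alt_{m_i}$ has $\nu(U_i)\leq\nu(m_i!)/2$.
\end{itemize}
Let $M_T$ denote the kernel of the map from $T$ onto $\prod_{i\in I}\alt_{m_i'}$. By \eqref{eighth}, the $m_i'$ are large.

\begin{lem}\label{admissible}
Let an admissible subgroup $T$ act on a set $\cA$, and assume one of the following.
\begin{enumerate}
\item[(a)] The set $\cA$ is an affine space for $T$.
\item[(b)] We have $\cA=\prod\cB_j$, where $T$ permutes the nonempty sets $\cB_j$ and the stabilizer of each $\cB_j$ induces a solvable group on it.
\end{enumerate}
Then some point stabilizer is admissible, with index set contained in that of $T$.
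\end{lem}

\begin{proof}
(a) We use induction on $|T|+|\cA|$. If the linear part $W$ has a proper nonzero submodule $W_1$, choose a point of $\cA/W_1$ and then a point in its fibre. So we may assume that $W$ is irreducible, of characteristic $r$.

Suppose that $M_T$ has a non-normal Sylow $\ell$-subgroup $R$ with $\ell\neq r$. The fixed points of $R$ form an affine space for $N=\bN_T(R)$, and $T=M_TN$, so $N$ is admissible. Choose a point $\alpha$ for $N$ by induction. As $R$ is a Sylow subgroup of $(M_T)_\alpha$, the Frattini argument gives $T_\alpha=(M_T)_\alpha N_\alpha$. Hence $T_\alpha$ is admissible.

Otherwise $M_T$ has a normal $r$-complement. Its fixed points form a $T$-invariant affine subspace, so either $T$ has a fixed point or the complement acts trivially. In the second case $M_T$ centralizes $W$ and acts by translations. It is then transitive or trivial on $\cA$. If it is transitive, then $T=M_TT_\alpha$ for every $\alpha$, and we are done. So we may assume that $\cA$ is an affine space for $\prod_{i\in I}\alt_{m_i'}$. If two factors act nontrivially on $W$, then the first cohomology vanishes by the K\"unneth formula, and there is a fixed point. Otherwise at most one factor acts nontrivially on $\cA$. Apply Lemma \ref{affine} to it, and remove its index from $I$ if necessary.

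(b) We use induction on $|\cA|$. Shrinking the sets $\cB_j$, we may assume that the stabilizer of each is transitive on it. Take a $T$-orbit of sets with $|\cB_j|>1$, and choose a system of maximal blocks in each, compatibly with $T$. Primitive solvable groups are affine, so the product of these block systems is an affine space for $T$. Choose a point of it by (a), and replace these $\cB_j$ by the chosen blocks.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alt}]
We first find $\theta\in\Irr(b_K)$ with $X_\theta$ admissible. For each component $L_j$, let $\cB_j$ be the set of characters in its block that are trivial on $\bZ(L_j)_p$. Then $\prod\cB_j$ is a set of characters in the block of $E$. By Schreier's conjecture and Lemma \ref{admissible}(b), one of them has admissible stabilizer in $X$.

Now ascend a normal series of $G$ from $E$ to $K$ with abelian factors $K_{j+1}/K_j$, and let $\theta_j\in\Irr(K_j)$ be the character already chosen. The characters over $\theta_j$ in the block of $K_{j+1}$ form one orbit under multiplication by those linear characters of $K_{j+1}/K_j$ that fix the block. So they form an affine space for $X_{\theta_j}$, and Lemma \ref{admissible}(a) provides $\theta_{j+1}$. Its stabilizer in $X$ is $K_{j+1}$ times its stabilizer in $X_{\theta_j}$, and so is admissible. This produces $\theta$.

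Next consider triples $(T,N,\eta)$ such that $T$ is admissible, $K\leq N\leq M_T$, $N\lhd T$, the character $\eta\in\Irr(N|\theta)$ is $T$-invariant, and every member of $\Irr(T|\eta)$ induces irreducibly to $X$. One example is $(X_\theta,K,\theta)$. Choose one with $|T:N|$ minimal.

Suppose that $N<M_T$, and let $N_1/N\leq M_T/N$ be a chief factor of $T$. If it is abelian, then $\Irr(N_1|\eta)$ is an affine space for $T$. If not, pass to an isomorphic character triple with $N$ central. Then $\Irr(N_1|\eta)$ is a product as in Lemma \ref{admissible}(b). In both cases some $\eta_1\in\Irr(N_1|\eta)$ has admissible stabilizer $T_1$, and $(T_1,N_1,\eta_1)$ contradicts minimality.

Hence $T/N\cong\prod_{i\in I}\alt_{m_i'}$. By Lemma \ref{sym}, there is $\psi\in\Irr(T|\eta)$ with $\nu(\psi)-\nu(\eta)\geq\sum_{i\in I}\nu(m_i'!)/2$. Applying \eqref{rel} to $\psi^X$, we obtain
\[e\geq\sum_{i\notin I}\Big(\nu(\alt_{m_i})-\frac{\nu(m_i!)}2\Big)+\sum_{i\in I}\frac{\nu(m_i'!)}2\geq\frac14\sum_{i=1}^s\nu(m_i!).\qedhere\]
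\end{proof}

We apply this to permutation groups. By a theorem of P. J. Cameron \cite{Cam}, if a primitive group of large degree $m$ does not contain $\alt_m$, then at least half of the subsets of its domain have trivial stabilizer. We call such subsets \emph{regular}.

\begin{lem}\label{perm}
Let $S\leq\operatorname{Sym}(\Omega)$ be a quotient of $G/K$ such that $\nu(S:S_\Gamma)\leq e$ for all $\Gamma\subseteq\Omega$. Then there is an $S$-invariant partition of $\Omega$ into parts of size $O(e^3)$ whose kernel $S_0$ satisfies $\nu(S:S_0)\leq5e$.
\end{lem}

\begin{proof}
By Proposition \ref{alt}, we can choose $k=O(e)$, with $k\geq m_0$, so that the alternating composition factors of $S$ have degree at most $(k-1)(p-1)$, and Cameron's theorem applies in degrees at least $k$.

We claim that every transitive action of $S$ has a colouring with $k$ colours whose stabilizer induces a $p'$-group. Let $\Delta$ be a minimal block of size greater than one, $Y$ the primitive group induced on it, and $Y_1\lhd Y$ the group induced by the kernel of the block system. It is enough to find $k$ inequivalent colourings of $\Delta$ with $p'$-stabilizers in $Y_1$, since these can encode a colouring of the block system given by induction. If $Y_1=1$, take the constant colourings. If $|\Delta|\leq(k-1)(p-1)$, partition $\Delta$ into $j\leq k-1$ parts of size less than $p$, and colour the parts using each of the $\binom kj\geq k$ sets of $j$ colours. In the remaining case $Y$ does not contain the alternating group. Then colour a regular subset and its complement, using each pair of colours. This proves the claim.

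On each orbit of $S$ we now define blocks $\Delta_0\subseteq\Delta$ and a subset. If the orbit has at most $k$ points, let $\Delta_0=\Delta$ be the whole orbit, and take the empty subset. Otherwise let $\Delta$ be minimal among blocks of size at least $k$, and let $\Delta'$ be a maximal block inside it. Let $Y$, of degree $m$, be the primitive group induced on the translates of $\Delta'$ in $\Delta$. Use $k$ subsets of $\Delta$ of different sizes to encode the colouring of the translates of $\Delta$ given by the claim. Every $p$-element stabilizing the resulting subset fixes all translates of $\Delta$.

If $m\leq4k^2$, put $\Delta_0=\Delta$. If $m>4k^2$ and $Y\geq\alt_m$, put $\Delta_0=\Delta'$. In the remaining case, regular subsets for $Y$ occur in at least $\sqrt m/2\geq k$ sizes, because at most $2^m/\sqrt m$ subsets have a given size. We use these as our $k$ subsets. Then the $p$-elements above fix all translates of $\Delta'$, and we redefine $\Delta=\Delta_0=\Delta'$.

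Let $S_0\leq S_1$ be the kernels on the translates of all the $\Delta_0$ and of all the $\Delta$, respectively. The union of the chosen subsets shows that $\nu(S:S_1)\leq e$. The group $S_1/S_0$ is a subdirect product of alternating and symmetric groups of degree at least $m_0$. So it lies between some $\prod\alt_{m_i}$ and $\prod\sym_{m_i}$, and Proposition \ref{alt} gives $\nu(S_1:S_0)\leq4e$.
\end{proof}

\section{Groups without components}\label{sec:nocomp}

In this section $\bF^*(G)=Z\times Q$, where $Z$ is a central $p'$-group and $Q=\bO_p(G)$. Then $B$ is reduced and $K=ZQ$. By Lemma \ref{K}, $D$ is a Sylow $p$-subgroup and $\Irr(B)=\Irr(G|\lambda)$ for some $\lambda\in\Irr(Z)$.

\begin{thm}\label{nocomp}
We have $\nu(G/Q)=O(e^5)$, and hence $e(D)=O(e^5)$.
\end{thm}

Let $X$ be subnormal in $G$, and let $V$ be an elementary abelian $X$-invariant section of $Q$. Let $Y$ be the group induced by $X$ on $W=\Irr(V)$. By Clifford's theorem,
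\begin{equation}\label{orbits}
\nu(Y:Y_w)\leq e\qquad\text{for all }w\in W.
\end{equation}
We call $(Y,W)$ a \emph{homogeneous pair} if $Y$ is normal in a group $Y^+\leq\GL(W)$ whose normal subgroups all act homogeneously on $W$.

For such a pair, let $A$ be maximal among the abelian subgroups of $Y$ that are normal in $Y^+$. Put $C=\bC_Y(A)$ and $F=\bF(C)$. Then $A$ is cyclic, $Y/C$ is a group of field automorphisms of $\FF_p[A]$, and $F$ is a $p'$-group. Every characteristic abelian subgroup of $F$ lies in $A=\bZ(F)$. So $F/A$ is abelian, and commutation identifies it with $\operatorname{Hom}(F/A,A)$. In particular, an element of $C$ centralizing $F/A$ induces an inner automorphism of $F$.

Let $E(Y)$ be the product of the components of $Y$. Let $Y_1$ consist of the elements of $Y$ that centralize $F/A$ and normalize each component, and put $Y_2=\bC_{Y_1}(E(Y))$. Since $\bC_C(FE(Y))=A$, we have $Y_2\cap C=F$. Thus $Y_2$ is $p$-nilpotent with cyclic Sylow $p$-subgroups.

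\begin{lem}\label{kill}
Let $U$ be subnormal in $Y$, and let $N,U_0\lhd U$ with $N$ homogeneous on $W$. Let $W_0$ be an irreducible $N$-submodule, of dimension $d$ over its endomorphism field $\FF_q$. Suppose that
\[|W_0:\bC_{W_0}(x)|>2q|\Aut(N)|\]
for all $x\in U\setminus U_0$ stabilizing $W_0$. Then $\nu(U:U_0)\leq e$.
\end{lem}

\begin{proof}
The stabilizer of $W_0$ induces on it a group of order less than $q|\Aut(N)|$. So some nonzero $w\in W_0$ is fixed by none of these elements $x$. As $w$ generates $W_0$, we have $U_w\leq U_0$. Now use \eqref{orbits}.
\end{proof}

Below, $q$ and $d$ refer to the subgroup $N$ in hand, and the codimension of $x$ means $\log_q|W_0:\bC_{W_0}(x)|$. If $N$ is a product of components $L_j$, then $W_0$ is a tensor product of absolutely irreducible $\FF_qL_j$-modules. We denote their dimensions by $c_j\geq2$, so that $d=\prod c_j$. As $L_j$ is $2$-generated, $|\Aut(L_j)|\leq|L_j|^2\leq q^{2c_j^2}$.

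\begin{lem}\label{Y1}
For a homogeneous pair, $\nu(Y:Y_1)=O(e)$.
\end{lem}

\begin{proof}
First take $N=F$. Then $|F:A|=d^2$ and $|A|<q$, so $\log_q|\Aut(F)|=O(\log^2(2d))$. If $x$ does not centralize $F/A$, then some $z=[y,x]$ with $y\in F$ lies outside $A$. This $z$ is conjugate to a nontrivial scalar multiple of itself, so it has codimension at least $d/2$. Hence $x$ has codimension at least $d/4$. Either $d$ is bounded or Lemma \ref{kill} applies. In both cases $\nu(Y:\bC_Y(F/A))=O(e)$.

Next let $N=L_1\cdots L_t$ be the product of the components that are not normal in $Y$, and let $c=\max c_j$. Conjugate components have the same $c_j$, so $d\geq2^{t-2}c^2$, while $\log_q|\Aut(N)|\leq t^2+2tc^2$. Suppose that $x$ moves $L_1=\langle y_1,y_2\rangle$, and write $W_0=W_1\otimes W'$ with $L_1$ acting on $W_1$.

A vector fixed by both elements $y_i^{-1}y_i^x$ corresponds to a linear map $W_1^*\to W'$ whose kernel is $L_1$-invariant. Such a map is determined by the image of one nonzero vector. So these vectors form a space of dimension at most $d/2$. It contains the common fixed space of $x$, $x^{y_1}$ and $x^{y_2}$, so $x$ has codimension at least $d/6$. Either $t$ is bounded or Lemma \ref{kill} applies.
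\end{proof}

\begin{lem}\label{factor}
If $S$ is a composition factor of $G$ of Lie type in characteristic $p$, then $\nu(S)=O(e^2)$.
\end{lem}

\begin{proof}
We may assume that $\nu(S)$ exceeds a large multiple of $e$. Let $X$ be a minimal subnormal subgroup of $G/ZQ$ with quotient $S$. It is perfect and has a unique maximal normal subgroup. Since $\bO_p(X)=1$, it acts faithfully on the sum of its composition factors in $Q$. Let $W$ be the dual of a nontrivial one, and let $Y$ be the induced group.

If $W$ is imprimitive, then $Y$ acts primitively on some system of imprimitivity. The resulting group has $S$ as a quotient, so it has a regular subset. A vector with that support contradicts \eqref{orbits}. Hence $(Y,W)$ is a homogeneous pair. Every proper normal subgroup of $Y$ has index divisible by $|S|$, so $Y=Y_1=C$ by Lemma \ref{Y1}. Schreier's conjecture then gives $Y=FE(Y)$, so $Y$ is quasisimple. As this holds for all $W$, the group $X$ is quasisimple. It is the image of a component $L$ of $G/Q$.

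If $S$ has nonabelian Sylow $p$-subgroups, apply Corollary \ref{count} and Lemma \ref{defchar} to $L$. Otherwise $S=\PSL_2(p^f)$. If $L$ meets $ZQ/Q$ trivially, then the Steinberg character of $L$ lies below $B$, and $f\leq e$.

In the remaining case $p$ is odd and $X=S$. A four-subgroup of $X$ has a common eigenvector $w\in W$, and it normalizes $X_w$. By \eqref{orbits}, $\nu(X_w)\geq f-e>f/2+1$. By Dickson's list of subgroups, $X_w$ lies in a unique Borel subgroup. This Borel subgroup must contain the four-subgroup, which is impossible.
\end{proof}

\begin{lem}\label{Y2}
For a homogeneous pair, $\nu(Y:Y_2)=O(e^3)$.
\end{lem}

\begin{proof}
By Lemma \ref{Y1}, it suffices to consider the groups that $Y_1$ induces on three sets of components. For the alternating components of degree at least $m_0$, Proposition \ref{alt} gives the bound $4e$.

Let $N=L_1\cdots L_t$ be the product of the components of Lie type in characteristic $p$. By Lemma \ref{factor}, $\log_p|L_j|=O(e^2)$. A nontrivial class of $L_j/\bZ(L_j)$ has at least $p$ elements. So by \eqref{LS}, $L_j$ is generated by $O(e^2)$ conjugates of any noncentral element. Each $x\in N\setminus\bZ(N)$ has a commutator of this kind in some $L_j$, and therefore has codimension at least $d/O(e^2)$.

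Now $d\geq2^t$ and $\log_q|\Aut(N)|=O(t^2+te^2)$. So either $t=O(\log(2e))$, or Lemma \ref{kill} applies with $U=N$ and $U_0=\bZ(N)$ and gives $t\leq e$. In both cases $\sum\nu(\Aut(L_j))=O(e^3)$.

Finally, let $N$ be the product of the remaining components. The Landazuri--Seitz bounds \cite{LaS} give $\log|L_j|=O(\log^2c_j)$, whence $\log|\Aut(N)|=O(\log^2d)$. If $x\in Y_1$ does not centralize $L_j$, then $L_j=[L_j,x]$ is generated by at most $\log_2|L_j|$ commutators $[y,x]$. So $x$ has codimension at least $d/O(\log^2d)$. Either $d$, and with it $|N|$, is bounded, or Lemma \ref{kill} gives $\nu(Y_1:\bC_{Y_1}(N))\leq e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nocomp}]
Since $e(Q)\leq e$, the second assertion follows from the first. Let $\Phi=\Phi(G)\cap Q$ and $V=Q/\Phi$. By Gasch\"utz's theorem, $V$ is a completely reducible module with a complement in $G/\Phi$.

(I) We bound $H=G/\bC_G(V)$. Suppose that $N\lhd H$ and that $V=\bigoplus V_j$ is an $N$-invariant decomposition. We claim that
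\begin{equation}\label{summands}
\nu(N)\leq e\cdot\max_j\nu(N/\bC_N(V_j)).
\end{equation}
Let $N_0$ be the preimage of $N$ in the complement. As long as a $p$-element of $N_i$ acts nontrivially on some $V_j$, put $N_{i+1}=\bC_{N_i}(V_j)$ and discard $V_j$. The products of the $N_i$ with the summands not yet discarded form a subnormal series. Its factors $V_j\rtimes N_i/N_{i+1}$ have nonabelian Sylow $p$-subgroups. By Corollary \ref{count} there are at most $e$ steps, which proves \eqref{summands}.

Write $\Irr(V)=\bigoplus_{\omega\in\Omega}W_\omega$, where $H$ permutes the summands and each is a primitive module for its stabilizer. Let $H_1$ be the kernel of the action on $\Omega$, and let $Y$ be the group it induces on $W_\omega$. Then $(Y,W_\omega)$ is a homogeneous pair.

If $V_\omega$ is the summand of $V$ dual to $W_\omega$, then $V_\omega\rtimes Y_2$ is a subnormal section of $G$. Corollary \ref{count} and Lemma \ref{quotient} give a block of full defect, with heights at most $e$, of a central $p'$-extension of a subgroup of $p'$-index in this section. Apply Lemma \ref{exp}(b), with $M$ the preimage of $V_\omega\bO_{p'}(Y_2)$. It shows that the cyclic Sylow $p$-subgroups of $Y_2$ have order at most $p^e$. So $\nu(Y)=O(e^3)$ by Lemma \ref{Y2}, and $\nu(H_1)=O(e^4)$ by \eqref{summands}.

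Every subset of $\Omega$ is the support of a vector. So by \eqref{orbits}, Lemma \ref{perm} applies to $H/H_1$. Let $H_0/H_1$ be the kernel of the resulting partition. On the sum of the $V_\omega$ over one part, $H_0$ induces a group whose order has valuation at most $O(e^3)+\nu(H_1)$. Now \eqref{summands} gives $\nu(H_0)=O(e^5)$, and so $\nu(H)=O(e^5)$.

(II) We bound $\bC_G(V)/Q$. By the Frattini argument, $\bO_{p'}(G/\Phi)=Z\Phi/\Phi$. Let $S_1,\ldots,S_t$ be the simple quotients of the components of $G/\Phi$. They have order divisible by $p$, and $\bC_G(V)/ZQ$ embeds in $\Aut(\prod S_i)$. So it suffices to show that $\sum\nu(S_i)=O(e^4)$.

For $J\subseteq\{1,\ldots,t\}$, let $X_J$ be the last term of the derived series of the preimage of the corresponding product of components. If $J\neq\emptyset$, then $R=[Q,X_J]$ is nontrivial, lies in $X_J$, and satisfies $R=[R,X_J]$. Choose a chief factor $R/R_1$ of $X_J$; it is noncentral. Let $J'\subsetneq J$ be the set of indices whose components centralize it. The group $Y$ induced on $\Irr(R/R_1)$ is an irreducible central product of quasisimple groups. It gives a homogeneous pair in which $Y_2=\bZ(Y)$ is a $p'$-group. By Lemma \ref{Y2},
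\[\sum_{i\in J\setminus J'}\nu(S_i)=O(e^3).\]

Now work modulo $R_1$. The perfect group $X_{J'}$ centralizes $R$ and $(X_J\cap ZQ)/R$, so it centralizes $X_J\cap ZQ$. By the three subgroups lemma, it commutes with $X_{J\setminus J'}$. Hence it meets $R$ trivially. It follows that $X_J/X_{J'}$ has nonabelian Sylow $p$-subgroups.

Starting with $J=\{1,\ldots,t\}$ and repeating, we reach the empty set in at most $e$ steps, by Corollary \ref{count}. This gives the required bound.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:proof}

We need three more facts about components. The second adapts the argument with supports in \cite[Section 3]{MRS}.

\begin{lem}\label{two}
The irreducible characters in a block $b$ of positive defect of a group $L$ are not all conjugate under $\Aut(L)$.
\end{lem}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $L$. If they were all conjugate, then $\chi(1)$ and $[\chi_P,1_P]$ would be constant on $\Irr(b)$. The character $\sum_{\chi\in\Irr(b)}\chi(1)\chi$ vanishes on $P\setminus\{1\}$. So $\chi(1)=|P|[\chi_P,1_P]$, and $b$ would have defect zero.
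\end{proof}

\begin{prop}\label{permcomp}
Let $B$ be reduced, and let $S$ be the permutation group induced by $G$ on its set $\Omega$ of components. Then $\nu(S)=O(e^5)$.
\end{prop}

\begin{proof}
The block of each component $L$ dominates a block of positive defect of $L/\bZ(L)_p$. By Lemma \ref{two}, we can choose two characters in each of these blocks, a red one and a blue one, so that no red character is $G$-conjugate to a blue one. For $\Gamma\subseteq\Omega$, multiply the red characters on $\Gamma$ and the blue ones elsewhere. If $\theta\in\Irr(b_K)$ lies over the product, then $G_\theta$ stabilizes $\Gamma$. By \eqref{rel}, $\nu(S:S_\Gamma)\leq e$. So Lemma \ref{perm} provides a partition of $\Omega$, with kernel $N_0$ in $G$.

As long as $D\cap N_j$ moves a component in some part $\Delta$, let $N_{j+1}$ be the centralizer in $N_j$ of all components in $\Delta$. The group $D\cap N_j$ contains a noncentral element of each of these components, so $(D\cap N_j)/(D\cap N_{j+1})$ is nonabelian. By Corollary \ref{count} there are at most $e$ steps.

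The image of $D\cap N_0$ in $S$ is therefore a section of a product of at most $e$ groups of the form $\Out(L/\bZ(L))\wr\operatorname{Sym}(\Delta)$, taken over the components in the parts used. So it has width $O(e^4)$. Its exponent is $O(e^3)$, because it preserves each part. By Lemma \ref{K} it is a Sylow $p$-subgroup of the image of $N_0$, and the result follows.
\end{proof}

\begin{lem}\label{centres}
If $B$ is reduced, then at most $3e$ components $L$ have $\bZ(L)_p$ noncyclic.
\end{lem}

\begin{proof}
We first check that $D\cap L$ is nonabelian for such $L$. By the list of Schur multipliers \cite[Section 6.1]{GLS}, there are two possibilities. The first is that $L$ is of Lie type in characteristic $p$, with nonabelian Sylow $p$-subgroups. Then its block, not being nilpotent, has full defect. The second is that $p=2$ and $L=\operatorname{Spin}^+_{4k}(q)$ with $q$ odd. Then by \cite{BDR} the block is equivalent to the principal block of a Levi subgroup, with the same defect group. This Levi subgroup is not a torus, as the block is not nilpotent. So it contains a quaternion group.

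By Corollary \ref{count}, at most $e$ components have $D\cap L$ nonabelian modulo $\bZ(L)$. For the others with $D\cap L$ nonabelian, we have $1\neq(D\cap L)'\leq\bZ(L)$. By averaging, some $\mu\in\Irr(\bZ(E)_p)$ is nontrivial on at least half of these derived subgroups. A character over $\mu$ in the block of $E$ is a product of characters of the components, and its height is the sum of their heights. By Lemma \ref{normalp}(a), each component in that half contributes at least one. So there are at most $2e$ components of the second kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By the height zero theorem we may assume that $e=e(B)\geq1$. The Fong--Reynolds and K\"ulshammer--Puig reductions show that $B$ is Morita equivalent, over a complete discrete valuation ring, to a reduced block with an isomorphic defect group \cite[Proposition 6.1]{EEL}. Such equivalences preserve heights, so we may assume that $B$ is reduced.

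Let $G_1$ be the intersection of the normalizers of the components, and put $D_1=D\cap G_1$. By Proposition \ref{permcomp}, $\nu(D:D_1)=O(e^5)$. By Corollary \ref{count} and Theorem \ref{semisimple},
\begin{equation}\label{first}
e(D_1/\bC_{D_1}(E))=O(e^3).
\end{equation}

Next, apply Lemma \ref{quotient} to $E\lhd G_1$ and a character of height zero. We obtain a block $B^*$ of a group $G^*$, with defect group isomorphic to $D_1/(D\cap E)$ and $e(B^*)\leq e$. Let $Y$ be the last term of the derived series of $G^*$. The inertia group used contains $E\bC_G(E)$, with solvable quotient, and $\bF^*(\bC_G(E))=\bZ(G)Q$. It follows that $\bF^*(Y/\bZ(Y))$ is a $p$-group.

If $N=\bO_{p'}(G^*)$ is not central, then $[N,Y]\leq N\cap Y\leq\bZ(Y)$, so the perfect group $Y$ centralizes $N$. Applying Lemma \ref{quotient} to $N$ then lowers $|G^*:Z^*|$, and changes neither the defect group nor $Y/\bZ(Y)$. So we may assume that $\bO_{p'}(G^*)$ is central. A component of $G^*$ would lie in $Y$, so there is none. Theorem \ref{nocomp} now gives
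\begin{equation}\label{second}
e(D_1/(D\cap E))=O(e^5).
\end{equation}
Put $Q_0=\bZ(E)_p=(D\cap E)\cap\bC_{D_1}(E)$. By \eqref{pgroups}, \eqref{first} and \eqref{second}, we have $e(D_1/Q_0)=O(e^5)$.

Finally, let $G_2$ be the centralizer in $G_1$ of all the noncyclic groups $\bZ(L)_p$. These groups have bounded order, so $\nu(G_1:G_2)=O(e)$ by Lemma \ref{centres}. Cyclic groups have abelian automorphism groups, so $G_3=\bO^{p'}(G_2)$ induces a $p$-group on $Q_0$. Put $D_3=D\cap G_3=D\cap G_2$. The block of $\bC_{G_3}(Q_0)$ covered by $B$ is $G$-invariant, and hence $G_3=D_3\bC_{G_3}(Q_0)$. By Lemma \ref{normalp}(b),
\[e(D_3)\leq e+e(D_3/Q_0)\leq e+e(D_1/Q_0)=O(e^5).\]
Since $\nu(D:D_3)=O(e^5)$, the theorem follows from \eqref{pgroups}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By \cite[Theorem 12.26]{Isa}, $D$ has an abelian subgroup of index at most $p^{4e(D)}$. By the Chermak--Delgado theorem, it has a characteristic one of index at most $p^{8e(D)}$. A group of order $p^n>1$ has derived length at most $1+\log_2n$. Now apply Theorem \ref{A}.
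\end{proof}

\begin{rem}
The bound on the derived length has the right order of magnitude. Indeed, the unitriangular group $P$ of degree $n$ over $\FF_p$ has $\dl(P)=\lceil\log_2n\rceil$ and $e(P)<n^2/4$. We do not expect the exponent $5$ in Theorem \ref{A} to be optimal, and our argument does not decide whether a linear bound holds.
\end{rem}

\begin{rem}
Theorem \ref{A} has no converse for arbitrary groups. Let $p$ be odd and $a=\nu(q-1)\geq1$. The principal block of $\GL_p(q)$ has defect group $D=C_{p^a}\wr C_p$, so $e(D)=1$, yet it contains a character of height $a(p-1)$. For $p$-solvable groups and odd $p$, on the other hand, Moret\'o and Navarro \cite{MN} proved that $e(B)\leq2e(D)$.
\end{rem}

\end{document}
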